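% Claude. Autonomous unpublished manuscript
\magnification=\magstep1
\input amssym.def
\baselineskip=13pt
\def \ab {^{\rm ab}}
\def \E {{\cal E}}
\def \CC {{\cal C}}
\def \DD {{\cal D}}
\def \O {{\cal O}}
\def \Z {{\Bbb Z}}
\def \F {{\Bbb F}}
\def \Q {{\Bbb Q}}
\def \C {{\Bbb C}}
\def \P {{\Bbb P}}
\def \G {{\Bbb G}}
\def \m {{\frak m}}
\def \n {{\frak n}}
\def \dd {{\frak d}}
\def \rr {{\frak r}}
\def \Pic {{\rm Pic}}
\def \Br {{\rm Br}}
\def \cd {{\rm cd}}
\def \ord {{\rm ord}}
\def \div {{\rm div}}
\def \card {{\rm card}\,}
\def \trdeg {{\rm trdeg}}
\def \qed {\hfill\lower0.9pt\vbox{\hrule \hbox{\vrule height 0.2 cm
  \hskip 0.2 cm \vrule height 0.2 cm}\hrule}}

\centerline{\bf On Free Absolute Galois Groups in Dimension Three}

\bigskip

{\narrower\noindent{\bf Abstract.} We prove that the maximal abelian extension of the 3-variable Laurent series field $\bar\F_p((x,y,z))$ has a free absolute Galois group. The same holds for $\bar\F_p((x,y))(z)$, for $\bar\F_p(z)((x,y))$, and for all finite extensions of these three fields. Over any algebraically closed field $k$ of positive characteristic, freeness for $k((x,y,z))\ab$ is shown to be equivalent to projectivity for $k(x,y)\ab$. In two variables we give a corresponding criterion for an arbitrary coefficient field. \par}

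\medskip

\noindent {\bf \S1: Introduction.}

\medskip

This paper gives new fields $K$ whose maximal abelian extension $K\ab$ has a free absolute Galois group. For $K=\Q$ this property is Shafarevich's conjecture. In dimension two it was proved by Harbater [Ha, Theorem~4.5] for the fraction field $k((x,y))$ of $k[[x,y]]$, with $k$ separably closed. His theorem was carried over to other two-dimensional henselian rings by Pop [Po], and to other extensions of $k((x,y))$ in [BHH].

Here we obtain it in dimension three. By Theorem~5.2, the absolute Galois group of $K\ab$ is free if $K$ is a finite extension of one of the fields
$$\bar\F_p((x,y,z)), \qquad \bar\F_p((x,y))(z), \qquad \bar\F_p(z)((x,y)).$$

Freeness amounts to quasi-freeness together with projectivity [HS, Theorem~2.1]. For $K=k((x_1,\dots,x_n))$, quasi-freeness is known for every $k$ and every $n\ge 2$, by Pop [Po] and Paran [Pa]; and it passes to $K\ab$ by [Ha, Theorem~2.4]. So it is projectivity that has confined the above results to dimension two, where it is a theorem of Colliot-Th\'el\`ene, Ojanguren and Parimala [COP]. They remove the ramification of a Brauer class by extracting a root of an element of $K$. The class is then trivial, because it extends to a model whose closed fibre is a curve over a separably closed field.

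We begin in the same way, but in dimension three the closed fibre is a surface, and three obstructions remain. First, the class may be non-zero at the generic points of this surface. We split it there by a counting argument over finite fields. Second, the surface is in general reducible, and a generically trivial class on it need not be trivial. We split such a class by a cyclic cover in which suitable curves decompose. Third, line bundles on the closed fibre need not lift to the model. In characteristic $p$ we show that they lift after being raised to a power of $p$.

One would like to have freeness for $k((x_1,\dots,x_n))\ab$ for all $n \ge 2$ and all algebraically closed $k$. We do not prove this. By Theorem~5.3 it would imply that $k(t_1,\dots,t_{n-1})\ab$ is projective, which is the projectivity half of the conjecture of Pop recorded in [Ha, \S1], a strengthening of a conjecture of Bogomolov [Bo]. Theorem~5.3 also gives the converse for $n=2$, and for $n=3$ in positive characteristic.

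Section~2 contains reductions. Section~3 treats the first of the three obstructions (Theorem~3.4), and Section~4 treats the other two (Propositions~4.2 and~4.3). These are combined in Section~5.

\bigskip

\noindent {\bf Section 2. Abelian extensions and models.}

\medskip

As in [Ha], a field is called {\it free}, {\it quasi-free} or {\it projective} if its absolute Galois group is. Projective means of cohomological dimension at most $1$, and this passes to algebraic extensions. Quasi-free of rank $m$ means that each non-trivial finite split embedding problem has exactly $m$ proper solutions.

Throughout, local rings are Noetherian, cohomology is \'etale, and $\ell$ is a prime other than the characteristic. A class in $H^2(X,\mu_\ell)$ is {\it algebraic} if it comes from $\Pic(X)$ in the Kummer sequence. Such a class vanishes at every field-valued point of $X$. If a field $F$ contains all roots of unity, let $F_\ell \subset F\ab$ be obtained by adjoining the $\ell^r$-th roots of all elements of $F$, for all $r$.

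\medskip

\noindent{\bf Lemma 2.1.} {\sl Let $F$ be a field containing all roots of unity.

a) $F\ab$ is projective if and only if for every $\ell$ and every finite separable extension $L/F$, each class in $H^2(L,\mu_\ell)$ vanishes over $LF_\ell$. In that case the same vanishing holds for inseparable $L$, and $(F')\ab$ is projective for every algebraic extension $F'/F$.

b) If $F\subset K\subset F((t))$ and $K\ab$ is projective, then so is $F\ab$.}

\medskip

\noindent{\it Proof.} a) In characteristic $p$ we always have $\cd_p\le 1$ [Se, II 2.2]. By Kummer theory $F\ab/F_\ell$ has degree prime to $\ell$, so $\cd_\ell(F\ab)=\cd_\ell(F_\ell)$. This is at most $1$ if and only if $H^2(M,\mu_\ell)=0$ for all finite separable $M/F_\ell$ [Se, II 2.3]. Since cohomology commutes with direct limits of fields, the first assertion follows. The others hold because $LF_\ell/F_\ell$ and $(F')\ab/F\ab$ are algebraic.

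b) A class in $H^2(L,\mu_\ell)$ vanishes over $LK_\ell$, by (a). For each $r$, every element of $F((t))^*$ is an $\ell^r$-th power times some $ct^i$ with $c\in F^*$. So the class vanishes over $L'((t^{1/\ell^r}))$, for some $r$ and some finite extension $L'$ of $L$ in $LF_\ell$. The Brauer group of $L'$ injects into that of this field. \qed

\medskip

Let $A$ be an excellent local domain that contains a field and all roots of unity, and let $K$ be a finitely generated extension of its fraction field. A {\it model} of $K$ is an integral projective $A$-scheme $Y$ with function field $K$. We write $Y_L$ for its normalization in a finite extension $L$; this is finite over $Y$. For related results on extending torsors after an abelian base change, see [COP] and [CGR].

\medskip

\noindent{\bf Lemma 2.2.} {\sl Let $L/K$ be finite and separable, and let $\alpha\in H^2(L,\mu_\ell)$. After replacing $L$ by a finite extension in $LK_\ell$, there is a model $Y$ of $K$ such that $\alpha$ extends to $H^2(Y_L,\mu_\ell)$.}

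\medskip

\noindent{\it Proof.} By [MS], $\alpha$ is a sum of cup products of Kummer classes. Since any two models are dominated by a third, it suffices to extend the Kummer class of one $a\in L^*$. Let $\sum_{i=0}^n c_ia^i=0$ be its minimal equation over $K$, and write $n!=\ell^rN$ with $N$ prime to $\ell$. For $i<j$ with $c_ic_j\ne0$, adjoin to $L$ an $\ell^{r+1}$-th root $\rho_{ij}$ of $(c_i/c_j)^{n!/(j-i)}$, and put $u_{ij}=a^N/\rho_{ij}^\ell$. At any valuation of $L$, two of the non-zero terms $c_ia^i$ have the same value; and then the corresponding $u_{ij}$ is a unit.

Choose $Y$ so that the coefficients of the minimal polynomial of each $u_{ij}$ define a morphism from $Y$ to a projective space. The closure of the graph of $u_{ij}$ in $Y_L\times\P^1$ then has finite fibres over the normal scheme $Y_L$, so $u_{ij}$ is a morphism to $\P^1$. Hence at each point of $Y_L$ some $u_{ij}$ is a unit. The torsors $w^\ell=u_{ij}$ glue to a $\mu_\ell$-torsor on $Y_L$, which extends the class of $a^N$. This suffices because $N$ is prime to $\ell$. \qed

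\bigskip

\noindent {\bf Section 3. Surfaces over $\bar\F_p$.}

\medskip

In this section $k=\bar\F_p$ and $F=k(t_1,t_2)$. Let $L/F$ be a finite separable extension of degree greater than $1$, and let $\pi:S\to\P^2$ be a smooth projective model of it. Choose a dense open $\Omega\subset\P^2$ over which $\pi$ is finite \'etale, and put $S^\circ=\pi^{-1}(\Omega)$. A divisor on $S$ is {\it admissible} if all its components meet $S^\circ$.

A {\it flag} is a pair $(\Gamma,w)$, where $\Gamma$ is a prime divisor on $S$ and $w$ is a closed point of its normalization. Its {\it center} is the image $x\in S$ of $w$; if $\Gamma$ is smooth at $x$ we also write $(\Gamma,x)$. The flag is {\it good} if $x\in S^\circ$ and the curve $\pi(\Gamma)$ is smooth at $\pi(x)$. In that case $\Gamma$ is smooth at $x$, and we call $x$ a {\it good point} of $\Gamma$. On an admissible curve all but finitely many flags are good.

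Let $\Phi$ be the free abelian group on the flags. An element of $\Phi$ is a {\it cycle} if its coefficients sum to zero on each curve and at each center. For $\xi\in K_2(L)$, with tame symbols $\partial_\Gamma\xi\in k(\Gamma)^*$, put
$$\Delta(\xi)=\sum \ord_w(\partial_\Gamma\xi)\,(\Gamma,w).$$
This is a cycle, because principal divisors have degree zero and the Gersten sequence is a complex. For distinct prime divisors $B,B'$, put
$$[B,B']=\sum_w \ord_w(B'|_B)\,(B,w)-\sum_{w'}\ord_{w'}(B|_{B'})\,(B',w'),$$
and extend this bilinearly to divisors without common components. The part $[B,B']_x$ centered at $x$ has total degree zero. We normalize the tame symbol so that $\Delta\{g,f\}=[\div\,g,\div\,f]$ whenever the right side is defined.

The first lemma is a moving lemma for cycles. Its induction imitates the reduction of degrees used by Bass and Tate [BT].

\medskip

\noindent{\bf Lemma 3.1.} {\sl Let $z=\sum\ord_w(r_\Gamma)\,(\Gamma,w)$ be a cycle, where $r_\Gamma\in k(\Gamma)^*$ is constant for almost all $\Gamma$. Then for some $\eta\in K_2(L)$, the cycle $z-\Delta(\eta)$ involves only good flags.}

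\medskip

\noindent{\it Proof.} Write $\equiv$ for congruence modulo good flags and $\Delta(K_2(L))$. Only finitely many prime divisors are not admissible, and by weak approximation the tame symbols along them can be prescribed arbitrarily. So we may assume that $z$ involves only admissible curves. Since $z$ is a cycle, it suffices to show that any two flags on admissible curves with the same center $x$ are congruent.

Let $\Gamma$ be a reduced admissible divisor. Let $B$ be a general member of a sufficiently ample linear system, subject to having a given jet at $x$. Then $B$ avoids any given finite set not containing $x$. Away from $x$ it is transversal to $\Gamma$, and it does not contain both a point $y\in\Gamma$ and a second point above $\pi(y)$; for each of these failures imposes two conditions and depends on one parameter. Hence $B$ is admissible, and all flags of $[\Gamma,B]$ not centered at $x$ are good. If no jet is prescribed, all of them are good.

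Now let $B_1,B_2$ be admissible divisors without common components. Choose successively $B_1'\sim B_1$ and $B_2'\sim B_2$, each a difference of general ample curves. Then $[B_1,B_2]\equiv[B_1-B_1',B_2-B_2']\equiv0$. For $\Gamma$ and $B$ as in the previous paragraph, it follows that
$$[\Gamma,B]_x\equiv0. \eqno(1)$$

If $\Gamma$ and $\Gamma'$ are smooth at $x$, take $B$ transversal to both. Then (1) gives $(\Gamma,x)\equiv(B,x)\equiv(\Gamma',x)$; call this common class $\varepsilon$. We show that every flag $(\Gamma,w)$ on an admissible curve with center $x$ has class $\varepsilon$, by induction on the multiplicity $e$ of $\Gamma$ at $x$. Let $e\ge2$, and take formal coordinates $u_1,u_2$ with $u_1=0$ not tangent to $\Gamma$. Then $\hat\O_{\Gamma,x}$ is free over $k[[u_1]]$ on $1,u_2,\dots,u_2^{e-1}$. An element of its total ring of fractions having order $1$ at $w$, and order $0$ at the other branches, can be written as $u_1^iP$. Here $i\in\Z$, and $P\in k[[u_1]][u_2]$ has degree less than $e$ and is not divisible by $u_1$. So $P$ has multiplicity less than $e$.

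Choose $B$ and $B_0$ as above, approximating $P$ and $u_1$ to high order. Then $[\Gamma,B+iB_0]_x$ is $(\Gamma,w)$ minus a combination, of total degree $1$, of flags on curves of multiplicity less than $e$. By (1) and induction, $(\Gamma,w)$ has class $\varepsilon$. \qed

\medskip

Below, $\F_q$ runs over the finite fields over which all fixed data are defined, and ``rational'' means defined over $\F_q$. The symbols $O$ and $o$ refer to $q\to\infty$, and are uniform in the curves and points that vary. The next lemma is of a familiar type; cf.\ [En].

\medskip

\noindent{\bf Lemma 3.2.} {\sl Let $\Lambda$ be the linear system cut by sextic hypersurfaces on a fixed integral projective surface. On this surface let $G$ be a reduced curve of bounded degree, whose irreducible components $G_j$ are defined over $\F_q$. Let $y_1,\dots,y_t$ be distinct rational points, with $t\le3$, none of them a singular point of any $G_j$. Put $m_j=6\deg G_j-\card\{i:y_i\in G_j\}$. Then the number of $H\in\Lambda(\F_q)$ that pass through the $y_i$, and meet each $G_j$ in $6\deg G_j$ distinct rational points, is}
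$$\Bigl(\prod_j {1\over m_j!}+o(1)\Bigr)\,q^{\dim\Lambda-t}.$$

\noindent{\it Proof.} Let $\Lambda'\subset\Lambda$ consist of the members through the $y_i$. Let $G_j^*$ be the complement in $G_j$ of the $y_i$ and of the singular points of $G$. We use that sextics impose independent conditions on every subscheme of length at most $7$.

A general $H\in\Lambda'$ is transversal to each $G_j$ and meets $G_j^*$ in $m_j$ points. So there is a geometric monodromy group $\Pi\subset\prod S_{m_j}$. The variety of pairs $(H,y)$ with $y\in H\cap G_j^*$ is a projective bundle over $G_j^*$, hence is smooth and irreducible. The same holds for the variety of triples $(H,y,y')$ with $y\ne y'$. Thus $\Pi$ is doubly transitive on each factor.

Fix $y\in G_j^*$. A general $H\in\Lambda'$ tangent to $G_j$ at $y$ has contact exactly $2$ there, and elsewhere meets $G$ as a general member does. Over the strict henselization of $\Lambda'$ at this $H$, the varieties of pairs decompose into trivial sheets and one double sheet. The double sheet is regular and local, hence irreducible. So $\Pi$ contains a transposition in $S_{m_j}$ that is trivial on the other factors. Therefore $\Pi=\prod S_{m_j}$.

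It follows that the variety of general $H\in\Lambda'$, together with orderings of the sets $H\cap G_j^*$, is geometrically irreducible. It is defined by boundedly many equations and inequations of bounded degree. By [LW] it has $(1+o(1))q^{\dim\Lambda-t}$ rational points. \qed

\medskip

The next proposition is the main step of this section. As in index calculus, we keep only the relations that come from pairs of curves meeting in rational points, and these are far more numerous than the unknowns.

\medskip

\noindent{\bf Proposition 3.3.} {\sl If a cycle $z$ involves only good flags, then a positive multiple of $z$ is a sum of elements $\Delta\{g,f\}$ with $g\in L^*$ and $f\in F^*$.}

\medskip

\noindent{\it Proof.} Let $\theta:\Phi\to\Q$ be a homomorphism that kills all such elements. We must show that $\theta(z)=0$.

Let $\bar S$ be the normalization of $\P^2$ in $L$, with a fixed projective embedding. Let $a$ and $b$ be the dimensions of the systems of sextics on $\bar S$ and on $\P^2$. Let $\CC$ consist of the sextics on $\bar S$ whose pullback $C$ to $S$ is an admissible prime divisor mapping birationally onto $\pi(C)$. Let $\DD$ consist of the plane sextics $D$ such that $\pi^*D$ is an admissible prime divisor. Since $\deg\pi>1$, we always have $C\ne\pi^*D$. Put $m=(C\cdot\pi^*D)$. By hypothesis $\theta([C-C',\pi^*D-\pi^*D'])=0$, so there are functions $\lambda,\lambda'$ with
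$$\theta([C,\pi^*D])=\lambda(C)+\lambda'(D)\qquad (C\in\CC,\ D\in\DD). \eqno(2)$$
From now on, members of $\CC$ and $\DD$ are taken to be defined over $\F_q$, and all points are rational.

{\it Step 1: Counting split pairs.} For $C\in\CC$ and an integral plane curve $D$, call $(C,D)$ {\it split} if $C\cap\pi^*D$ consists of $(C\cdot\pi^*D)$ rational points of $S^\circ$ having distinct images in $\P^2$. Then $\pi(C)$ and $D$ meet transversally, so all flags of $[C,\pi^*D]$ are good. Put $\gamma_t=1/(m-t)!$. Lemma~3.2 gives the following, for $t=1,2$.

\smallskip

\item{(a)} Given $C\in\CC$ and $t$ distinct good points of $C$, there are $(\gamma_t+o(1))q^{b-t}$ curves $D\in\DD$ such that $(C,D)$ is split and $\pi^*D$ contains these points.

\item{(b)} Given $D\in\DD$ and $t$ good points of $\pi^*D$ with distinct images, there are $(\gamma_t+o(1))q^{a-t}$ curves $C\in\CC$ through these points such that $(C,D)$ is split.

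\item{(c)} Let $x,x'$ be good points of $C\in\CC$ and let $x,x''$ be good points of $C'\in\CC$, with $\pi(x')\notin\pi(C')$ and $\pi(x'')\notin\pi(C)$. There are $(\gamma_2^2+o(1))q^{b-3}$ curves $D\in\DD$ such that $(C,D)$ and $(C',D)$ are split and $\pi^*D$ contains $x,x',x''$.

\smallskip

\noindent Here $G$ is respectively $\pi(C)$, the image of $\pi^*D$ in $\bar S$, and $\pi(C)\cup\pi(C')$. We have added the requirements that the varying curve lie in $\CC$ or $\DD$, and that the intersection points lie above distinct points of $\Omega$. These are conditions of bounded complexity, so they do not affect the estimates provided that they hold for a general member through the given points. And they do hold. The pullback of such a member to $S$ is irreducible, by Bertini's theorem [Jo, Th\'eor\`eme~6.3]. The member avoids any finite set of other points. It does not contain two points of $G$ with the same image, since that imposes two conditions and depends on one parameter. Finally, an irreducible $C$ that meets $\pi^*D$ in $(C\cdot\pi^*D)$ points with distinct images is reduced and birational to its image.

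{\it Step 2: The values of $\theta$ on the curves in $\CC$.} For $x\in S^\circ(\F_q)$, let $\DD_x$ be the set of $D\in\DD$ such that $x$ is a good point of $\pi^*D$. It has $(1+o(1))q^{b-1}$ elements. Let $\varphi(x)$ be the mean of $\theta(\pi^*D,x)+\lambda'(D)/m$ over $\DD_x$. At good points, put
$$u(C,x)=\theta(C,x)-{\lambda(C)\over m}-\varphi(x),\qquad v(D,x)=\theta(\pi^*D,x)+{\lambda'(D)\over m}-\varphi(x).$$
We claim that $u$ and $v$ vanish identically for large $q$. Let $|u|^2$ and $|v|^2$ be the sums of the squares of all their values. For a split pair in $\CC\times\DD$, let $U$ and $V$ be the sums of $u(C,x)$ and of $v(D,x)$ over the $m$ points of intersection. By (2), $U=V$. We estimate $\sum(U-V)^2$, summed over all these split pairs.

By (a), the contribution of a given $C$ to $\sum U^2$ is
$$q^{b-1}\sum_x(\gamma_1+o(1))\,u(C,x)^2+q^{b-2}\sum_{x\ne x'}(\gamma_2+o(1))\,u(C,x)u(C,x').$$
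Now $\sum_{x\ne x'}u(C,x)u(C,x')\ge-\sum_xu(C,x)^2$. Also $(\sum_x|u(C,x)|)^2=O(q)\sum_xu(C,x)^2$, because $C$ has $O(q)$ points. This gives the first of the inequalities
$$\sum U^2\ge(\gamma_1-o(1))\,q^{b-1}|u|^2,\qquad \sum V^2\ge(\gamma_1-o(1))\,q^{a-1}|v|^2. \eqno(3)$$
The second follows in the same way from (b). The terms with $\pi(x)=\pi(x')$ are absent there, but this changes the estimate only by $O(q^{a-2})|v|^2$.

To estimate $\sum UV$, fix $x$. Let $I_x$ be the set of pairs $i=(C,x')$ such that $x,x'$ are distinct good points of $C \in \CC$; it has $O(q^a)$ elements. Put $c_i=u(C,x')+u(C,x)/(m-1)$. Let $\chi_i$ be the function on $\DD_x$ that is $1$ at $D$ if $(C,D)$ is split and $x'\in\pi^*D$, and is $0$ otherwise. Put $\psi_i=\chi_i-\gamma_2/q$. Use the standard inner product for functions on $\DD_x$. Since $v(\cdot,x)$ is orthogonal to the constants,
$$\sum UV=\sum_x\Bigl\langle v(\cdot,x),\sum_{i\in I_x}c_i\chi_i\Bigr\rangle=\sum_x\Bigl\langle v(\cdot,x),\sum_{i\in I_x}c_i\psi_i\Bigr\rangle.$$

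By (a) we have $\langle\psi_i,\psi_j\rangle=\langle\chi_i,\chi_j\rangle-(\gamma_2^2+o(1))q^{b-3}$. Fix $i=(C,x')$ and let $j=(C',x'')$ vary. If (c) applies, this inner product is $o(q^{b-3})$. There are $O(q^{a-2})$ curves $C'$ through $x$ with $\pi(x')\in\pi(C')$; and on each other $C'$ there are $O(1)$ points $x''$ with $\pi(x'')\in\pi(C)$. So (c) applies to all but $O(q^{a-1})$ indices $j$. For these the inner product is $O(q^{b-3})$, unless $\pi(x'')=\pi(x')$. That last case occurs for $O(q^{a-2})$ indices, and then the inner product is $O(q^{b-2})$. Thus $\sum_j|\langle\psi_i,\psi_j\rangle|=o(q^{a+b-3})$ for each $i$, and hence
$$\Bigl|\sum_{i\in I_x}c_i\psi_i\Bigr|^2=o(q^{a+b-3})\sum_{i\in I_x}c_i^2.$$
Moreover $\sum_x\sum_{i\in I_x}c_i^2=O(q)|u|^2$. So the Cauchy-Schwarz inequality gives
$$\sum UV=o(1)\cdot q^{(b-1)/2}|u|\cdot q^{(a-1)/2}|v|. \eqno(4)$$
Since $\sum(U-V)^2=0$, the estimates (3) and (4) force $u=v=0$ for large $q$, as claimed.

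{\it Step 3: The curves in $z$.} Let $\Gamma$ occur in $z$, and let $D_0=\pi(\Gamma)$, of degree $d_0$. The divisor $\pi^*D_0$ consists of admissible curves $\Gamma_j$, each of multiplicity one, and of curves contracted in $\bar S$. The latter are disjoint from every $C\in\CC$. We may suppose that the $\Gamma_j$ and the centers of the flags of $z$ are defined over $\F_q$. For a good point $x$ of $\Gamma_j$, put $\rho(x)=\theta(\Gamma_j,x)-\varphi(x)-\kappa_j$, where $\kappa_j$ is chosen so that $\rho$ has mean zero on $\Gamma_j$.

For $D\in\DD$ we have $6D_0\sim d_0D$. So by (2) and the hypothesis on $\theta$, the number $\theta([C,\pi^*D_0])-d_0\lambda(C)/6$ is the same for all $C$ such that $(C,D_0)$ is split. As $u=0$ and $(C\cdot\pi^*D_0)=md_0/6$, this says that the sum of $\rho$ over $C\cap\pi^*D_0$ is a constant $\kappa$ for these $C$.

Average this sum over those $C$ that pass through a given good point $x$. By Lemma~3.2, applied as in (b), the proportion of them that also pass through a good point $x'\in\Gamma_j$ with $\pi(x')\ne\pi(x)$ is $(e_j+o(1))/q$. Here $e_j$ is bounded and does not depend on $x'$. Since $\rho$ has mean zero on each $\Gamma_j$, we get $\kappa=\rho(x)+o(1)\max|\rho|$. Averaging over $x$ gives $\kappa=o(1)\max|\rho|$. So $\max|\rho|=o(1)\max|\rho|$, and $\rho=0$ for large $q$.

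Thus for large $q$, the value of $\theta$ on each flag $(\Gamma,x)$ of $z$ is $\varphi(x)$ plus a number that depends only on $\Gamma$. Since $z$ is a cycle, $\theta(z)=0$. \qed

\medskip

The multiple in Proposition~3.3 may be divisible by $\ell$. This does no harm, because $F_\ell$ contains roots of every $\ell$-power order. The use of weights below is as in [CR].

\medskip

\noindent{\bf Theorem 3.4.} {\sl The field $\bar\F_p(t_1,t_2)\ab$ is projective.}

\medskip

\noindent{\it Proof.} By Lemma~2.1(a), we must show that each $\alpha\in H^2(L,\mu_\ell)$ vanishes over $M=LF_\ell$. By Lemma~2.2 and resolution of singularities, after enlarging $L$ in $M$ we may assume that $\alpha$ extends to a surface $S$ as above.

For a field $L'\supset k$, let $T(L')$ be the inverse limit over $r$ of the groups $H^2(L',\mu_{\ell^r}^{\otimes2})$. This is a twist of the Tate module $T_\ell\Br(L')$, and so is torsion-free. Let $h:K_2(L')\to T(L')$ be the Galois symbol. Identify $\mu_\ell^{\otimes 2}$ with $\mu_\ell$. By [MS], $\alpha$ is the first component of $h(\xi)$ for some $\xi\in K_2(L)$. Since $\alpha$ is unramified on $S$, each $\partial_\Gamma\xi$ is an $\ell$-th power. So $\Delta(\xi)=\ell z$, with $z$ as in Lemma~3.1. That lemma and Proposition~3.3 give $\eta\in K_2(L)$, an integer $N\ge1$, and elements $g_i\in L^*$, $f_i\in F^*$, such that
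$$\omega=N(\xi-\ell\eta)-\ell\sum\{g_i,f_i\}$$
satisfies $\Delta(\omega)=0$.

The tame symbols of $\omega$ therefore lie in the divisible group $k^*$. Hence $h(\omega)$ is unramified on $S$, and lies in $T_\ell\Br(S)(1)$. This is a torsion-free quotient of $H^2(S,\Z_\ell(2))$. If $S$ and $\omega$ are defined over $\F_q$, then $h(\omega)$ is fixed by the geometric Frobenius. But by [De], the eigenvalues of Frobenius on $H^2(S,\Q_\ell(2))$ have absolute value $q^{-1}$. So $h(\omega)=0$.

In $T(M)$ we have $h\{g_i,f_i\}=0$, since $f_i$ is an $\ell^r$-th power in $M$ for all $r$. So $Nh(\xi-\ell\eta)=0$ in $T(M)$, and hence $h(\xi-\ell\eta)=0$ there. The first component of this element is the image of $\alpha$. \qed

\bigskip

\noindent {\bf Section 4. Closed fibres.}

\medskip

Given a scheme $X$ over $\P^N$ and a form $s$ of degree $\ell d$, let $X_s\to X$ be the cyclic cover $w^\ell=s$, inside the total space of $\O(d)$. It is finite and flat, and it is \'etale where $s\ne0$. In characteristic $p$, a {\it $p$-power} of a line bundle means its $p^j$-th power for some $j\ge0$. We will use, as in [Ke], that a $p$-power of any line bundle extends over a given nilpotent thickening; this holds because a power of Frobenius on the thickening factors through the subscheme.

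\medskip

\noindent{\bf Lemma 4.1.} {\sl Let $k$ be algebraically closed of characteristic $p>0$. Let $S$ be a smooth projective surface over $k$, possibly disconnected, and let $\phi:S\to\P^N$ be generically finite onto its image on each component. Let $W\subset S$ be a reduced divisor, let $\Sigma$ be a finite set of smooth points of $W$, and let $\dd$ be a divisor supported on $\Sigma$ such that $\O_W(\dd)$ extends to a line bundle on $S$. Then there is a form $s$, of degree divisible by $\ell$ and non-zero at the points of $\Sigma$, with the following property. If $\dd'$ is a divisor on $W_s$ supported over $\Sigma$ whose push-forward is $\dd$, then a $p$-power of $\O(\dd')$ extends to $S_s$.}

\medskip

\noindent{\it Proof.} Let ${\cal H}$ be a line bundle on $S$ such that ${\cal H}(-W)$ is very ample and $H^1(S,{\cal H}(-W))=0$. Any divisor of a section of ${\cal H}|_W$ that is supported at smooth points of $W$ is then cut out by curves in $|{\cal H}|$. A general such curve is smooth: off $W$ by Bertini's theorem, and on $W$ because its normal derivative can be varied.

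Since $\O_W(\dd)$ extends to $S$, we can thus find smooth curves $M_1,M_2$ that cut out $\rr+\dd$ and $\rr$, for some effective divisor $\rr$ on the smooth locus of $W$. Enlarge $\Sigma$ so that it contains the support of $\rr$. In the same way, choose smooth curves $C_0$ and $C_x$ (one for each $x\in\Sigma$) that all cut out the same divisor $\rr'$, where $\rr'$ has multiplicity one at each point of $\Sigma$.

Let $T=\phi(S)$. There is a smooth dense open subset $T^\circ$ over which $\phi$ is a finite universal homeomorphism followed by a finite \'etale map. Choose the above curves one after another, each general, and let $C$ be their disjoint union. Then each component of $C$ meets $\phi^{-1}(T^\circ)$, and distinct curves have no common component in their images. Moreover the pairs of distinct points of $\phi^{-1}(T^\circ)-W$ with the same image depend on at most two parameters, and containing such a pair imposes two conditions on a curve. So $C\to T$ is injective outside a finite set. Let $\bar C$ be its image, with normalization $\tilde C$. Then $C\to\tilde C$ is bijective.

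Let $\Theta\subset\bar C$ be a finite set that meets each component and contains the singular points, the points outside $T^\circ$, and the images of the points of $C$ lying on $W$. Let $t$ be a linear form with no zero on $\Theta$. For large $d$ there is an $h\in H^0(\tilde C,\O(d))$ such that $h/t^d$ agrees to high order, at each point above $\Theta$, with an arbitrarily assigned $\ell$-th root of unity. We assign a primitive root $\zeta$ to the point $x$ of $C_x$, for each $x\in\Sigma$, and we assign $1$ to all other points. Then $h^\ell/t^{\ell d}$ is congruent to $1$ modulo the conductor, so $h^\ell$ descends to $\bar C$. For large $d$ it extends to a form $s$, and the ideal sheaf of $\bar C$ is generated by forms of degree $\ell d$. The zeros of $h$ lie over smooth points of $\bar C$ in $T^\circ$. After adding to $s$ a general form that vanishes on $\bar C$, the differential of $s|_T$ is non-zero at these points. So $T_s$ is smooth above them.

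The equation $w=h$ lifts each component $B$ of $C$ isomorphically to a curve $B'\subset S_s$. We claim that $p^jB'$ is a Cartier divisor for some $j$. Where $s\ne0$ this is clear, since $S_s$ is smooth there. Consider a point of $B'$ at which $s=0$. Near its image in $T_s$, the graph of $h$ is a smooth curve on a smooth surface, and so is a Cartier divisor. The map $S_s\to T_s$ is there a universal homeomorphism followed by an \'etale map. So near the given point the pullback of the graph is supported on $B'$, with multiplicity a power of $p$. This proves the claim.

Our curves meet $W$ only where $s\ne0$. Let $x'$ be the point above $x\in\Sigma$ at which $w=t^d$, and let $\sigma$ be the automorphism $w\mapsto\zeta w$. Then $C_x'-C_0'$ cuts out $\sigma x'-x'$ on $W_s$. Also $M_1'-M_2'$ cuts out a divisor supported over $\Sigma$ with push-forward $\dd$. This divisor differs from $\dd'$ by a combination of the divisors $\sigma^i(\sigma x'-x')$. The lemma follows. \qed

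\medskip

\noindent{\bf Proposition 4.2.} {\sl Let $k$ be a field, let $E\to\P^N_k$ be a finite morphism, and let $\alpha\in H^2(E,\mu_\ell)$ be a class that vanishes over the residue field of every point of $E$.

a) If $\dim E\le1$, then $\alpha$ is algebraic.

b) If $\dim E=2$, and $k$ is algebraically closed of characteristic $p>0$, then $\alpha$ becomes algebraic on $E_s$ for some form $s$.}

\medskip

\noindent{\it Proof.} We may assume that $E$ is reduced. Indeed, nilpotents do not affect $H^2(\cdot,\mu_\ell)$; and line bundles extend over nilpotent thickenings in case (a), while $p$-powers of them do in case (b).

Suppose that $\nu:S\to E$ is proper, and is an isomorphism outside a closed subset $Z\subset E$ with inverse image $W$. Write $\E$ for this square of schemes. For $G=\mu_\ell$ or $\G_m$, let $H^i(\E,G)$ be the cohomology of the mapping fibre of $R\Gamma(S,G)\oplus R\Gamma(Z,G)\to R\Gamma(W,G)$. By proper base change, $H^i(\E,\mu_\ell)=H^i(E,\mu_\ell)$. So there are exact sequences
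$$H^1(\E,\G_m)\to H^2(E,\mu_\ell)\to H^2(\E,\G_m), \eqno(5)$$
$$\Pic(S)\oplus\Pic(Z)\to\Pic(W)\buildrel\delta\over\to H^2(\E,\G_m)\to H^2(S,\G_m)\oplus H^2(Z,\G_m). \eqno(6)$$
The group $H^1(\E,\G_m)$ classifies pairs of line bundles on $S$ and $Z$ together with an isomorphism over $W$. Let $\bar\alpha$ be the image of $\alpha$ in $H^2(\E,\G_m)$. We will take $S$ regular. Then $\bar\alpha$ vanishes in $H^2(S,\G_m)$, because this group injects into the Brauer groups of the generic points.

a) Take $Z$ finite, such that $E-Z$ is a regular curve, and let $S$ be the regular completion of that curve. Then $\Pic(W)=0$ and $\alpha$ vanishes on $Z$; so $\bar\alpha=0$ by (6). An element of $H^1(\E,\G_m)$ is given by a line bundle on $S$ with a trivialization over $W$. By weak approximation it is represented by a divisor on $E-Z$, and so comes from $\Pic(E)$. Now use (5).

b) Take $Z$ of dimension at most $1$, such that $E-Z$ is a smooth surface. Take $S$ to be a smooth projective surface in which $W$ is a divisor. Give $Z$ and $W$ their reduced structures. Every class in $H^2(Z,\mu_\ell)$ is algebraic, by (a) and Tsen's theorem. So by (6), $\bar\alpha=\delta(\O(\n))$ for a divisor $\n$ on the smooth locus of $W$.

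Since $\ell\bar\alpha=0$, there is a divisor $\n_0$ on the smooth locus of $Z$ such that the class of $\dd=\ell\n-\nu^*\n_0$ extends to $S$. We may choose $\n_0$ to avoid the images of the singular points and of the contracted components of $W$. We may also discard its points outside $\nu(W)$. Apply Lemma~4.1, with $\Sigma$ the union of the supports of $\n$ and $\nu^*\n_0$, and let $\E_s$ be the base change of $\E$ to $E_s$.

Let $\n_s$ be the pullback of $\n$ to $W_s$. Let $\n_0'$ be a divisor on $Z_s$ obtained by replacing each point of $\n_0$ by one point above it. Then $\dd'=\n_s-\nu^*\n_0'$ has push-forward $\dd$, so a $p$-power of $\O(\dd')$ extends to $S_s$. By (6) for $\E_s$, the pullback $\delta(\O(\n_s))$ of $\bar\alpha$ is killed by a power of $p$. It is also killed by $\ell$, so it is zero. Hence the pullback of $\alpha$ comes from $H^1(\E_s,\G_m)$.

By a theorem of Bhatt and Scholze, vector bundles on perfect schemes satisfy descent for proper surjections, and therefore glue along squares such as $\E_s$ [BS, Theorems~1.2 and~2.9]. Passing to perfections inverts $p$ in the cohomology of $\G_m$. So $\Pic(E_s)[1/p]\to H^1(\E_s,\G_m)[1/p]$ is surjective, and the pullback of $\alpha$ is algebraic. \qed

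\medskip

\noindent{\bf Proposition 4.3.} {\sl Let $A$ be an excellent henselian local ring, and let $X$ be a projective $A$-scheme with closed fibre $E$.

a) If $\dim E\le1$, then every line bundle on $E$ extends to $X$.

b) Suppose that $A$ has characteristic $p>0$, that $\dim E\le2$, and that all other fibres have dimension at most $1$. Then a $p$-power of every line bundle on $E$ extends to $X$.}

\medskip

\noindent{\it Proof.} By Artin approximation for excellent henselian local rings [Pp], we may assume that $A$ is complete. Let $\m$ be its maximal ideal, let $J=\m\O_X$, and let $X_n$ be the subscheme defined by $J^n$. By Grothendieck's existence theorem, it suffices to find compatible extensions to all $X_n$. Part (a) is standard: the obstructions lie in the groups $H^2(X,J^n/J^{n+1})$, which are zero.

In case (b), for every coherent sheaf on $X$, the group $H^3$ vanishes and $H^2$ has finite length. Now $\bigoplus_nH^2(X,J^n)$ is a finitely generated graded module over $\bigoplus_n\m^n$ [St, Tag 02O8]. Choose $c\ge1$ so that it is generated in degrees at most $c$, and so that the ideal $\m^c\subset A$ kills the generators. Then this ideal kills every $H^2(X,J^n)$.

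Let $n>2c$. An element of $H^2(X,J^n)$ is a sum of products of an element $a\in\m^c$, placed in degree $c$, with an element $y\in H^2(X,J^{n-c})$. The map $H^2(X,J^n)\to H^2(X,J^{n-c})$ sends such a product to $ay=0$; so this map is zero. Since $H^2(X,J^n)$ surjects onto $H^2(X,J^n/J^{n+1})$, the map
$$H^2(X,J^n/J^{n+1})\to H^2(X,J^{n-c}/J^{n+1}) \eqno(7)$$
is also zero.

The ideal $J^{n-c}/J^{n+1}$ has square zero. For a line bundle ${\cal L}_n$ on $X_n$, the map (7) sends the obstruction to extending ${\cal L}_n$ to $X_{n+1}$ to the obstruction to extending ${\cal L}_n|_{X_{n-c}}$ to $X_{n+1}$. So there is a line bundle ${\cal L}_{n+1}$ on $X_{n+1}$ that agrees with ${\cal L}_n$ on $X_{n-c}$. Start with an extension ${\cal L}_{2c+1}$ of a $p$-power of the given bundle, and proceed inductively. The bundles ${\cal L}_n|_{X_{n-c}}$ form the required compatible system. \qed

\bigskip

\noindent {\bf Section 5. Main results.}

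\medskip

We first reduce projectivity over a henselian ring to projectivity for a rational function field over its residue field. In the next two theorems, $A$ is an excellent henselian local domain of dimension at least $2$ that contains a field. Its residue field is $k$ and its fraction field is $K_0$. Let $K$ be a finitely generated extension of $K_0$, and put $n=\dim A+\trdeg(K/K_0)$.

\medskip

\noindent{\bf Theorem 5.1.} {\sl Suppose either that $n=2$ and $k$ contains all roots of unity, or that $n=3$ and $k$ is algebraically closed of positive characteristic. If $k(t_1,\dots,t_{n-1})\ab$ is projective, then so is $K\ab$.}

\medskip

\noindent{\it Proof.} By Hensel's lemma, $A$ contains all roots of unity. Let $L/K$ be finite and separable, and let $\alpha\in H^2(L,\mu_\ell)$. By Lemma~2.1(a), it suffices to show that $\alpha$ vanishes over $LK_\ell$; and we are free to enlarge $L$ within that field. By Lemma~2.2 we may assume that $\alpha\in H^2(X,\mu_\ell)$, where $X=Y_L$ for a model $Y\subset\P^N_A$ of $K$.

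By the dimension formula, $\dim X=n$. So the closed fibre $E$ of $X$ has dimension at most $n-1$. The generic fibre has dimension $n-\dim A\le1$. Any other fibre also has dimension at most $1$, since the closure of each of its components has larger dimension and is a proper subset of $X$.

Let $x\in E$, with image $y\in Y$. The residue field $k(y)$ is finite over some $k(t_1,\dots,t_i)$ with $i\le n-1$. So $k(y)\ab$ is projective, by Lemma~2.1. Hence the restriction of $\alpha$ to $k(x)$ is killed by adjoining the $\ell^r$-th roots of finitely many elements of $k(y)^*$, for some $r$. Lift these elements to units of $\O_{Y,y}$, and adjoin their $\ell^r$-th roots to $L$. This replaces $X$ by a finite cover, on which $\alpha$ vanishes at all points above $x$.

Do this for the generic points of $E$. Then $\alpha$ vanishes at the generic points of all $(n-1)$-dimensional components of the new closed fibre. If $n=3$, it vanishes at all the remaining points by Tsen's theorem. If $n=2$, it vanishes at all but finitely many points, and we repeat the construction for those. So we may assume that $\alpha$ vanishes at every point of $E$.

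By Proposition~4.2, $\alpha$ becomes algebraic on $E_{\bar s}$ for some form $\bar s$ over $k$, of degree $\ell d$. (If $\dim E\le1$, any form will do.) Lift $\bar s$ to a form $s$ over $A$. Then $X_s$ is finite over $X$ and has closed fibre $E_{\bar s}$. By proper base change, $H^2(X_s,\mu_\ell)=H^2(E_{\bar s},\mu_\ell)$. So by Proposition~4.3, $\alpha$ is algebraic on $X_s$.

Let $t$ be a coordinate on $\P^N_A$ that does not vanish identically on $Y$. Then $s/t^{\ell d}\in K$, so this element has an $\ell$-th root in $K_\ell$. Thus the generic point of $X$ lifts to an $LK_\ell$-valued point of $X_s$, and $\alpha$ vanishes over $LK_\ell$. \qed

\medskip

Combining this with Theorem~3.4 gives the result announced in the introduction.

\medskip

\noindent{\bf Theorem 5.2.} {\sl Suppose that $A$ contains $\bar\F_p$ and that $n+\trdeg(k/\F_p)\le3$.

a) Then $K\ab$ has cohomological dimension at most $1$.

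b) If $A$ is complete, then the absolute Galois group of $K\ab$ is a free profinite group of rank $\card K$. In particular this holds for every finite extension $K$ of $\bar\F_p((x,y,z))$, of $\bar\F_p((x,y))(z)$, or of $\bar\F_p(z)((x,y))$.}

\medskip

\noindent{\it Proof.} a) Either $n=2$, or $n=3$ and $k=\bar\F_p$. In both cases $k(t_1,\dots,t_{n-1})$ has transcendence degree at most $2$ over $\bar\F_p$. So its maximal abelian extension is projective, by Theorem~3.4 and Lemma~2.1. Now apply Theorem~5.1.

b) The fraction field of a complete local domain of dimension at least $2$ is semi-free, and hence quasi-free, of rank equal to its cardinality ([Po], [Pa]; see also [BP, Theorem~1.5]). So $K_0$ is quasi-free of rank $\card K$. The field $K_0$ is also large [Po], so $K_0(z)$ is quasi-free of the same rank [Ha, Theorem~3.4]. Since $K$ is finite over one of these two fields, its absolute Galois group is an open subgroup of a quasi-free group of rank $\card K$. Quasi-freeness and the rank are inherited by open subgroups [RSZ] and by commutator subgroups [Ha, Theorem~2.4]. So $K\ab$ is quasi-free of rank $\card K$. It is projective by (a), and is therefore free of that rank [HS, Theorem~2.1]. \qed

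\medskip

For Laurent series fields, the hypothesis of Theorem~5.1 is also necessary.

\medskip

\noindent{\bf Theorem 5.3.} {\sl Let $k$ be any field, let $n\ge2$, and let $K=k((x_1,\dots,x_n))$. Consider the conditions:

(i) $K\ab$ is free.

(ii) $k$ contains all roots of unity, and $k(t_1,\dots,t_{n-1})\ab$ is projective.

\noindent Then (i) implies (ii). The converse holds if $n=2$. It also holds if $n=3$ and $k$ is algebraically closed of positive characteristic.}

\medskip

\noindent{\it Proof.} Assume (i), so that $K\ab$ is projective. Suppose that for some $\ell$ the group of $\ell$-power roots of unity in $k$ has finite order $e$. The lexicographic valuation on $K$ has value group $\Z^n$ and residue field $k$. A decomposition group acts on tame inertia through the cyclotomic character, so in an abelian extension of $K$ the $\ell$-part of inertia is killed by $e$. Hence the value group of $K\ab$ lies between $\Z^n$ and $e^{-1}\Z_{(\ell)}^n$. So $K\ab$ has two elements whose values are independent modulo $\ell$. Their symbol algebra of degree $\ell$ is a division algebra, which contradicts projectivity. Thus $k$ contains all roots of unity.

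Now put $t_i=x_i/x_n$ and $F=k(t_1,\dots,t_{n-1})$. Then $F\subset K\subset F((x_n))$, so $F\ab$ is projective by Lemma~2.1(b). This proves (ii).

Conversely, in the two stated cases (ii) implies that $K\ab$ is projective, by Theorem~5.1. It is then free, exactly as in the proof of Theorem~5.2(b). \qed

\medskip

\noindent{\it Remarks 5.4.} a) If $k$ is separably closed then $k(t)$ is projective, and the case $n=2$ of Theorem~5.3 is [Ha, Theorem~4.5(b)]. For $n=2$, condition (ii) also holds if $k=\bar\F_p((u,v))$, by Theorem~5.2. By Jarden and Pop [JP], it holds if $k$ is a PAC field of characteristic zero that contains all roots of unity. So $k((x,y))\ab$ is free for these fields $k$ as well.

b) The restriction to $\bar\F_p$ in Theorem~5.2 comes from Section~3, where we count curves over finite fields. That argument gives no bound on the splitting extension that is independent of the field of definition, so it does not pass to larger algebraically closed fields by specialization. In particular, we do not decide whether $\C((x,y,z))\ab$ is free, nor any case of freeness with $n\ge4$ and $k$ algebraically closed.

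\bigskip

\noindent{\bf References.}

\medskip

\noindent[BHH] L.~Bary-Soroker, D.~Haran, and D.~Harbater. Permanence criteria for semi-free profinite groups. Math.\ Ann., {\bf 348} (2010), 539-563.

\smallskip

\noindent[BP] L.~Bary-Soroker and E.~Paran. Fully Hilbertian fields. Israel J.\ Math., {\bf 194} (2013), 507-538. Numbering as in arXiv:0907.0343.

\smallskip

\noindent[BT] H.~Bass and J.~Tate. The Milnor ring of a global field. In: ``Algebraic $K$-Theory II'', Lec.\ Notes in Math., {\bf 342}, Springer, 1973, pp.~349-446.

\smallskip

\noindent[BS] B.~Bhatt and P.~Scholze. Projectivity of the Witt vector affine Grassmannian. Invent.\ Math., {\bf 209} (2017), 329-423.

\smallskip

\noindent[Bo] F.~Bogomolov. On the structure of Galois groups of the fields of rational functions. Proc.\ Symp.\ Pure Math., {\bf 58.2} (1995), 83-88.

\smallskip

\noindent[CGR] V.~Chernousov, P.~Gille, and Z.~Reichstein. Resolving $G$-torsors by abelian base extensions. J.\ Algebra, {\bf 296} (2006), 561-581.

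\smallskip

\noindent[COP] J.-L.~Colliot-Th\'el\`ene, M.~Ojanguren, and R.~Parimala. Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes. Tata Inst.\ Fund.\ Res.\ Stud.\ Math., vol.~16, Narosa, 2002, pp.~185-217.

\smallskip

\noindent[CR] J.-L.~Colliot-Th\'el\`ene and W.~Raskind. ${\cal K}_2$-cohomology and the second Chow group. Math.\ Ann., {\bf 270} (1985), 165-199.

\smallskip

\noindent[De] P.~Deligne. La conjecture de Weil, I. Publ.\ Math.\ IHES, {\bf 43} (1974), 273-307.

\smallskip

\noindent[En] A.~Entin. Monodromy of hyperplane sections of curves and decomposition statistics over finite fields. Int.\ Math.\ Res.\ Not.\ (2021); arXiv:1805.05454.

\smallskip

\noindent[Ha] D.~Harbater. On function fields with free absolute Galois groups. J.\ Reine Angew.\ Math., {\bf 632} (2009), 85-103. Numbering as in the 2006 preprint, arXiv:math/0608584.

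\smallskip

\noindent[HS] D.~Harbater and K.~Stevenson. Local Galois theory in dimension two. Advances in Math., {\bf 198} (2005), 623-653.

\smallskip

\noindent[JP] M.~Jarden and F.~Pop. Function fields of one variable over PAC fields. Documenta Math., {\bf 14} (2009), 517-523.

\smallskip

\noindent[Jo] J.-P.~Jouanolou. ``Th\'eor\`emes de Bertini et Applications''. Progress in Math., vol.~42, Birkh\"auser, 1983.

\smallskip

\noindent[Ke] S.~Keel. Basepoint freeness for nef and big line bundles in positive characteristic. Annals of Math., {\bf 149} (1999), 253-286.

\smallskip

\noindent[LW] S.~Lang and A.~Weil. Number of points of varieties in finite fields. Amer.\ J.\ Math., {\bf 76} (1954), 819-827.

\smallskip

\noindent[MS] A.S.~Merkuriev and A.A.~Suslin. $K$-cohomology of Severi-Brauer varieties and the norm residue homomorphism. Math.\ USSR-Izv., {\bf 21} (1983), 307-340.

\smallskip

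\noindent[Pa] E.~Paran. Galois theory over complete local domains. Math.\ Ann., {\bf 348} (2010), 395-413.

\smallskip

\noindent[Po] F.~Pop. Henselian implies large. Annals of Math., {\bf 172} (2010), 2183-2195.

\smallskip

\noindent[Pp] D.~Popescu. General N\'eron desingularization and approximation. Nagoya Math.\ J., {\bf 104} (1986), 85-115.

\smallskip

\noindent[RSZ] L.~Ribes, K.~Stevenson, and P.~Zalesskii. On quasifree profinite groups. Proc.\ Amer.\ Math.\ Soc., {\bf 135} (2007), 2669-2676.

\smallskip

\noindent[Se] J.-P.~Serre. ``Cohomologie Galoisienne'', 4th ed., Lec.\ Notes in Math., {\bf 5}, Springer, 1973.

\smallskip

\noindent[St] The Stacks Project. $\langle$https://stacks.math.columbia.edu$\rangle$.

\end
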